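\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\gap}{gap}

\begin{document}

\title{Veech surfaces in genus two and the parity conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the square-tiled surfaces in $\HH(1,1)$ up to affine equivalence. This proves the parity conjecture and completes the classification of Veech translation surfaces in genus two.

We also count the Veech surfaces in $\HH(1,1)$ whose virtual triangle areas have a given gap above zero, and we prove Duryev's illumination conjecture.

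The proofs are elementary. They work by changing the way a surface splits into two slit tori.
\end{abstract}

\section{Introduction}

Let $X$ be a closed translation surface, defined by a holomorphic one-form $\omega$. It is a \emph{Veech surface} if the derivatives of its affine automorphisms form a lattice in $\SL(2,\R)$. Its orbit then projects to a Teichm\"uller curve in moduli space. Two translation surfaces are \emph{affinely equivalent} if they lie in the same $\GL^+(2,\R)$--orbit.

Smillie and Weiss \cite{SW} recognized Veech surfaces by a gap above zero in the areas of their virtual triangles. Forester, Tang, and Tao \cite{FTT} did the same using lengths of simple closed curves. Both papers show that, for fixed topology, a given gap allows only finitely many affine equivalence classes. The underlying problem is to say what these classes are.

In genus two this problem has been solved except for one family. The Veech surfaces in $\HH(2)$ were classified by McMullen \cite{McM05}, following work of Hubert and Leli\`evre \cite{HL} on surfaces with a prime number of squares. In $\HH(1,1)$, a Veech surface is either square-tiled or affinely equivalent to the regular decagon \cite{GJ,McM06}. The square-tiled surfaces in $\HH(1,1)$ are the remaining family.

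Normalize such a surface so that its absolute periods form the lattice $\Z^2$. Its area is then an integer $d\geq2$, and the period of a path joining its two zeros has some finite order $n$ in $\R^2/\Z^2$. We say that $X$ has \emph{type} $(d,n)$, and we call $n$ its \emph{torsion}. Affine equivalence of normalized surfaces means equivalence under $\SL(2,\Z)$. For odd $n$ there is a further invariant, the \emph{spin}
\[
 \epsilon(X)=\#\Big\{\text{Weierstrass points } P \ \colon\ n\int_z^P\omega\in\Z^2\Big\},
\]
where $z$ is either zero. Our main result is that there are no other invariants.

\begin{theorem}\label{main}
Let $d\geq2$ and $n\geq1$. If $n$ is even, the surfaces of type $(d,n)$ form one affine equivalence class. If $n$ is odd they form two classes, distinguished by $\epsilon$, with four exceptions: there is no surface of type $(2,1)$ or $(3,1)$, and there is one class of each of the types $(4,1)$ and $(5,1)$.
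\end{theorem}

This is the \emph{parity conjecture}, which is stated in \cite{Dur} as a count of the components of a curve $W_{d^2}[n]$ in the moduli space $\mathcal M_2$. Duryev proved it there for $d\leq5$, and for prime $d$ when $n$ is large in terms of $d$. We know of no other cases in the literature. Kappes and M\"oller \cite{KM} counted surfaces according to these invariants. The case $n=1$ gives the two orbits of primitive origamis in $\HH(1,1)$ predicted by Zmiaikou \cite{Zmi}.

Together with the results above, Theorem \ref{main} lists all Teichm\"uller curves in $\mathcal M_2$ generated by one-forms. Explicit representatives appear in Sections \ref{sec:two} and \ref{sec:one}. We do not treat higher genus, or quadratic differentials that are not squares.

The main tool is McMullen's description of a genus two surface as a connected sum of slit tori, and his use of Dehn twists to pass from one such sum to another \cite{McM07}; see also \cite{CM}. The plan of reducing to normal forms and then connecting them follows \cite{HL,McM05}. Two observations make this plan work in $\HH(1,1)$. First, Minkowski's theorem always provides a splitting with an infinite family of twists. Second, within such a family the arithmetic of the splitting can be altered one prime at a time. No computer verification is used.

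Next, let $\gap(X)$ be the infimum of the non-zero numbers $|u\wedge v|/\mathrm{Area}(X)$, where $u$ and $v$ are holonomy vectors of saddle connections. In $\HH(1,1)$, the finiteness theorem of \cite{SW} becomes an asymptotic formula.

\begin{theorem}\label{count}
A surface of type $(d,n)$ has $\gap(X)=1/(dn)$. The number of affine equivalence classes in $\HH(1,1)$ with $\gap(X)\geq1/R$ is $\frac32R\log R+O(R)$.
\end{theorem}

Finally, we obtain a structure theorem which also covers irrational relative periods.

\begin{theorem}\label{illum}
Let $X\in\HH(1,1)$ have absolute periods $\Z^2$, and suppose that some relative period is not in $\Z^2$. Then $X$ is obtained from a single flat torus by cutting two disjoint parallel slits of equal length and regluing them crosswise.
\end{theorem}

In \cite{Dur}, the surfaces of area $d$ with absolute periods $\Z^2$ are parametrized by the modular curve $X(d)$, which is itself tiled by squares. Shrinking the two slits traces a straight segment to a cusp of $X(d)$. Theorem \ref{illum} therefore gives the \emph{illumination conjecture}, proved there for $d\leq5$: the cusps illuminate every point that is not a vertex of the tiling.

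\section{Background}

\subsection{Splittings}

We write $u\wedge v=\det(u,v)$. A \emph{splitting} is a triple $(\Lambda_1,\Lambda_2,v)$, where $\Lambda_1,\Lambda_2$ are lattices with $\Lambda_1+\Lambda_2=\Z^2$, and $v\in\R^2$ is a non-zero vector such that the segment $[0,v]$ meets each $\Lambda_i$ only at $0$. Let $A_i=[\Z^2:\Lambda_i]$.

Slit the tori $\R^2/\Lambda_i$ along $[0,v]$ and glue them crosswise. The result is a surface in $\HH(1,1)$ with absolute periods $\Z^2$ and area $A_1+A_2$. Its zeros are the ends of the slit.

\begin{theorem}[\cite{McM07}, Theorem 1.7]
Every surface in $\HH(1,1)$ with absolute periods $\Z^2$ arises from a splitting. \qed
\end{theorem}

The group $\SL(2,\Z)$ acts compatibly on splittings and on surfaces. Two splittings are \emph{equivalent} if their surfaces lie in the same orbit. Interchanging the indices $1$ and $2$ does not change the surface.

For a splitting of type $(d,n)$ we have $A_1+A_2=d$. Put $V=nv\in\Z^2$, and let $s$ be the greatest common divisor of the coordinates of $V$. We call $s$ the \emph{content}. Since $v$ has order exactly $n$, we have $\gcd(s,n)=1$.

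\subsection{Widths and heights}

For a primitive vector $p\in\Z^2$, let $w_i(p)$ be the least positive integer with $w_i(p)p\in\Lambda_i$. Put
\[
 h_i(p)=A_i/w_i(p),\qquad w(p)=w_1(p)+w_2(p).
\]
Then $p\wedge\Lambda_i=h_i(p)\Z$, so $h_1(p)$ and $h_2(p)$ are coprime. When $p=V/s$ we write simply $w_i$ and $h_i$. Thus $V\wedge\Lambda_i=sh_i\Z$.

Applying an element of $\SL(2,\Z)$ puts a splitting in \emph{slit coordinates}:
\[
 V=(s,0),\qquad \Lambda_i=\langle(w_i,0),(t_i,h_i)\rangle,\qquad s<nw_i.
\]
In these coordinates a primitive vector $p=(x,y)$ has $V\wedge p=sy$ and
\begin{equation}\label{height}
 h_i(p)=\gcd(w_iy,\ t_iy-h_ix).
\end{equation}

A splitting is \emph{cyclic} if neither lattice is contained in $\ell\Z^2$ for any prime $\ell$. Suppose this holds. If $\ell\mid A_i$, then $\Lambda_i$ reduces modulo $\ell$ to a line $L_i$. If $\ell$ divides both areas, the two lines are distinct. A prime $\ell$ divides $h_i(p)$ exactly when it divides $A_i$ and $p$ reduces into $L_i$. In slit coordinates, $L_i$ is horizontal exactly when $\ell\mid h_i$.

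The next lemma follows from these remarks, \eqref{height}, and the Chinese remainder theorem.

\begin{lemma}\label{crt}
Consider a cyclic splitting in slit coordinates, and vectors $p=(x,y)$ with $y\geq1$ fixed.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\ell\nmid h_iy$, a congruence on $x$ modulo a power of $\ell$ ensures that $\ell\nmid w_i(p)$.
\item If $y$ is prime to $h_1$, some primitive $p$ has $h_1(p)=1$.
\item If $y\in\{1,2\}$, then $x$ can be chosen in any class modulo $4$ \textup{(}odd if $y=2$\textup{)} so that $h_1(p)h_2(p)$ is a power of two.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), solve $h_ix\equiv t_iy$ modulo the $\ell$--part of $A_i$. For (ii), a prime not dividing $y$ excludes at most one class of $x$. At a prime dividing $y$ we take $x$ to be a unit, so that $p$ is horizontal and lies outside $L_1$. For (iii), each odd prime excludes at most two classes.
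\end{proof}

We also use a standard fact. For integers $a,b$ and $c\neq0$, there is an integer $m$ with
\begin{equation}\label{gcdfact}
 \gcd(a+mb,c)=\gcd(a,b,c).
\end{equation}
Indeed, after dividing by $\gcd(a,b,c)$, take $m$ to be the product of the primes that divide $c$ but not $a$.

\subsection{The spin invariant}

The hyperelliptic involution acts on each slit torus by $x\mapsto v-x$. Its six fixed points are the points $(v+\lambda)/2$, where $\lambda$ runs over the three non-zero classes in $\Lambda_i/2\Lambda_i$, for $i=1,2$. Hence for odd $n$,
\begin{equation}\label{spin}
 \epsilon=\sum_{i=1}^2\#\{\lambda\in\Lambda_i/2\Lambda_i \ \colon\ \lambda\neq0,\ \lambda\equiv V \bmod 2\Z^2\}.
\end{equation}
By its definition, $\epsilon$ is invariant under $\GL(2,\Z)$.

\section{Changing the splitting}

\subsection{Exchanges and shears}

A vector $u$ is \emph{admissible} for $\Lambda_i$ if it is primitive in $\Lambda_i$ and $0<v\wedge u\leq A_i$. For example, in slit coordinates $(t_i,h_i)$ is admissible. The next lemma is the twisting construction of \cite{McM07}, in the form we need.

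\begin{lemma}\label{exchange}
Let $u_i$ be admissible for $\Lambda_i$, and choose $b_i\in\Lambda_i$ with $b_i\wedge u_i=A_i$. Let $m\in\Z$, and put
\[
 v'=v+m(u_1+u_2),\qquad \Lambda_i'=\langle u_i,\ b_i+m(u_1+u_2)\rangle.
\]
If $v'\wedge u_i>0$ for $i=1,2$, then $(\Lambda_1',\Lambda_2',v')$ is a splitting of the same surface. Moreover $A_i'-v'\wedge u_i=A_i-v\wedge u_i$.
\end{lemma}

\begin{proof}
The $i$th slit torus is the union of a parallelogram $P_i$ spanned by $v$ and $u_i$, and a cylinder $C_i$ with core $u_i$. The area of $C_i$ is $A_i-v\wedge u_i$, which may be zero.

In the surface, $P_1$ and $P_2$ are glued along the slits to form an annulus. This annulus develops onto the strip between the periodic broken line $B$ with vertices $0,u_1,u_1+u_2,\dotsc$ and its translate $B+v$. Now $B+v=B+v'$. Since $v'\wedge u_i>0$, the same strip is tiled by parallelograms $P_i'$ spanned by $v'$ and $u_i$.

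The sides of $P_i'$ parallel to $u_i$ are attached to $C_i$. So $P_i'\cup C_i$ is a slit torus with lattice $\langle u_i,\ b_i-v+v'\rangle$ and slit $v'$, as required.
\end{proof}

We call this operation an \emph{exchange}. A primitive vector $p\in\Z^2$ is \emph{shearable} if $u_i=w_i(p)p$ is admissible for both $i$. In that case every integer $m$ is allowed, the areas do not change, and we call the exchange a \emph{shear along $p$}.

For a splitting of type $(d,n)$, put $k=V\wedge p$. Then $p$ is shearable exactly when $0<k\leq n\min_i h_i(p)$. In \emph{coordinates adapted to $p$} we have
\[
 p=(-1,0),\qquad V=(T,k),\qquad \Lambda_i=\langle(w_i(p),0),(\tau_i,h_i(p))\rangle.
\]
After changing the sign of $m$, the shear is
\begin{equation}\label{shear}
 \tau_i\longmapsto\tau_i+m\,w(p),\qquad T\longmapsto T+mn\,w(p).
\end{equation}
The content and heights of the splitting are given by
\begin{equation}\label{invariants}
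 s=\gcd(T,k),\qquad sh_i=\gcd(w_i(p)k,\ B_i),\qquad\text{where } B_i=k\tau_i-Th_i(p).
\end{equation}
Under the shear,
\begin{equation}\label{Bshear}
 B_i\longmapsto B_i-m\,w(p)\big(nh_i(p)-k\big).
\end{equation}

\begin{lemma}\label{minkowski}
Let $u$ be admissible for $\Lambda_1$. The surface has a splitting $(\Lambda_1',\Lambda_2',v')$ in which $u$ is admissible for $\Lambda_1'$ and has shearable direction, and for which
\[
 A_1'-v'\wedge u=A_1-v\wedge u,\qquad u\wedge\Lambda_2'=u\wedge\Lambda_2.
\]
\end{lemma}

\begin{proof}
Put $a=v\wedge u$. By Minkowski's theorem on linear forms, there is a non-zero $u_2\in\Lambda_2$ with
\[
 |v\wedge u_2|\leq A_2,\qquad |u\wedge u_2|<a.
\]
We may take $u_2$ primitive in $\Lambda_2$. It is not parallel to $v$, since it would then be longer than $v$ and violate the second inequality. After a change of sign it is therefore admissible.

If $u\wedge u_2=0$, we are done. Otherwise, an exchange with $m=1$ or $m=-1$ lowers $v\wedge u$ by the positive integer $|u\wedge u_2|<a$, and raises $v\wedge u_2$ by the same amount. It preserves both $A_1-v\wedge u$ and $u\wedge\Lambda_2$. This can happen only finitely many times.
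\end{proof}

\begin{lemma}\label{cyclic}
If $p$ is shearable, then some shear along $p$ is cyclic.
\end{lemma}

\begin{proof}
The sheared lattice $\Lambda_1$ lies in $\ell\Z^2$ exactly when $\ell$ divides $w_1(p)$, $h_1(p)$ and $\tau_1+mw(p)$. Suppose $\ell$ divides the first two numbers. If $\ell\nmid w_2(p)$, just one class of $m$ modulo $\ell$ is bad. If $\ell\mid w_2(p)$, then $\ell\nmid\tau_1$ because $\Lambda_1+\Lambda_2=\Z^2$, and no class is bad.

The same applies to $\Lambda_2$. The primes involved are different, since $h_1(p)$ and $h_2(p)$ are coprime. The Chinese remainder theorem now gives $m$.
\end{proof}

\subsection{Standard position}

A splitting of type $(d,n)$ is in \emph{standard position} if
\[
 \Lambda_1=\Z\times A_1\Z,\qquad \Lambda_2=A_2\Z\times\Z,\qquad V=(T,k),\qquad 0<k\leq n.
\]
Its \emph{margin} is $nA_1-k$, which is $n$ times the area of the horizontal cylinder $C_1$. The margin determines both $A_1$ and $k$.

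\begin{proposition}\label{standard}
Consider a splitting of type $(d,n)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $u$ is admissible for $\Lambda_1$ and $u\wedge\Lambda_2=\Z$, then the splitting is equivalent to a standard position with margin $nA_1-V\wedge u$.
\item Suppose the splitting is cyclic, and let $\kappa\geq1$ be prime to $w_1h_2$. Then some $u\in\Lambda_1$ has $V\wedge u=\kappa sh_1$ and $u\wedge\Lambda_2=\Z$. In particular, if $nA_1-\kappa sh_1\geq0$, this number is the margin of an equivalent standard position.
\item In a standard position, changing $T$ by a multiple of $A_2k$ or of $n(A_2+1)-k$ gives an equivalent splitting.
\end{enumerate}
\end{proposition}

\begin{proof}
In (i), the vector $u$ is primitive in $\Z^2$. Lemma \ref{minkowski} makes $p=u$ shearable, with $w_1(p)=h_2(p)=1$. Pass to adapted coordinates, and apply an upper triangular matrix to make $\tau_2=0$.

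For (ii), use slit coordinates and put $u=\kappa(t_1,h_1)+j(w_1,0)$. For a prime $\ell$, let
\[
 N_\ell=\{u'\in\Lambda_1\ \colon\ u'\wedge\Lambda_2\subset\ell\Z\}.
\]
This subgroup contains $\ell\Lambda_1$. It is proper, since the reductions of $\Lambda_1$ and $\Lambda_2$ modulo $\ell$ are non-zero and span the plane. It contains $(w_1,0)$ exactly when $\ell\mid w_1h_2$. For such $\ell$ we have $u\notin N_\ell$, because $\ell\nmid\kappa$. For any other $\ell$, at most one class of $j$ modulo $\ell$ has $u\in N_\ell$. Only primes dividing $\kappa h_1w_2$ matter, because $u\wedge\Lambda_2$ contains that number. So a suitable $j$ exists.

For (iii), the map $(x,y)\mapsto(x+A_2y,y)$ preserves both lattices and adds $A_2k$ to $T$. The shear \eqref{shear} with $m=1$, followed by $(x,y)\mapsto(x-y,y)$, preserves both lattices and adds $n(A_2+1)-k$.
\end{proof}

By Lemmas \ref{minkowski} and \ref{cyclic}, every surface of type $(d,n)$ has a cyclic splitting. Taking $\kappa=1$ in (ii) shows that its orbit contains a standard position.

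\section{Surfaces of torsion at least two}\label{sec:two}

Throughout this section $n\geq2$. We first find a slit of small content, then simplify the splitting by shears, and finally reduce one of the areas to $1$.

\subsection{Finding a short slit}

\begin{proposition}\label{short}
If $d\geq3$, every splitting of type $(d,n)$ is equivalent to one with $s\leq n/2$.
\end{proposition}

\begin{proof}
Suppose that all splittings in some equivalence class have $s>n/2$. Take a standard position in the class. Since $s\mid k$ and $k\leq n<2s$, we have $k=s$. As $s$ is prime to $n$, we get $2\leq s<n$. All this remains true when $T$ is changed as in Proposition \ref{standard}(iii), so $s\mid A_2+1$.

Write $T=sx$. We can change $x$ by multiples of $A_2$ and of $e=n(A_2+1)/s-1$. Now $se\equiv n-s\pmod{A_2}$, and $s$ is prime to $A_2$. Hence we can change $x$ by any multiple of
\[
 g=\gcd(A_2,\ n-s).
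\]
If $A_2=1$, take $x=1$ and apply Proposition \ref{standard}(i) to $(0,1)$, with the indices interchanged. This gives a standard position whose second area is $d-1$. We may therefore assume that $A_2\geq2$.

Suppose that $|x|\geq2$ and $s|x|\leq nA_2$. Then $u_1=(-1,0)$ and $u_2=(0,x/|x|)$ are admissible. Since $s|x|>n$, an exchange replaces $V$ by $(\pm(s|x|-n),\ s+n)$. The new content is
\begin{equation}\label{newcontent}
 s'=\gcd(s+n,\ |x|+1),
\end{equation}
and by assumption $s'>n/2$.

First we rule out $(n,s)=(5,4)$ for every standard position in the class. In that case $A_2\geq3$ and $g=1$, so we may take $x=3$, which gives $s'=1$. There are now three cases.

\emph{Case 1: $g\geq3$.} Every class modulo $g$ contains an integer with $2\leq|x|\leq g$. Then $n/2<s'\leq n-s+1$. Together with $s>n/2$, this forces $s'=s=(n+1)/2$. But $s'$ divides $s+n$, so it is prime to $s$.

\emph{Case 2: we can take $x=2$.} Then $s'=3$, so $n\leq5$ and $3\mid s+n$. The only possibility is $(n,s)=(5,4)$, which has been ruled out.

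\emph{Case 3: $g=2$ and $x$ is odd.} Then $n$ and $s$ are odd and $A_2$ is even. Take $x=3$. The inequality $3s\leq nA_2$ is clear if $A_2\geq4$. It also holds if $A_2=2$, since then $(n,s)=(5,3)$. Now \eqref{newcontent} forces $s'=4$, so $(n,s)$ is $(5,3)$ or $(7,5)$. Applying Proposition \ref{standard}(i) to $u_2$ gives a standard position with $k\equiv3s\pmod n$. Thus $(n,k)$ is $(5,4)$ or $(7,1)$, and both are impossible.
\end{proof}

\subsection{Shearing one prime at a time}

\begin{proposition}\label{reduce}
A splitting with $s\leq n/2$ is equivalent to a cyclic splitting with the same areas which satisfies one of the following:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $s=h_1=h_2=1$;
\item $s=1$, $h_1h_2=2$, and $n$ is odd;
\item $s=2$, $h_1=h_2=1$, and $n,A_1,A_2$ are odd.
\end{enumerate}
\end{proposition}

\begin{proof}
Among equivalent splittings with these areas, choose $s$ to be least. In slit coordinates, a primitive vector $p=(x,y)$ is shearable whenever $0<sy\leq n$, and in particular when $y=1$ or $2$.

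A shear along $(0,1)$ has $k=s$, so it does not increase the content. By Lemma \ref{cyclic}, the least content is therefore attained by a cyclic splitting. Among these, choose one with $h_1h_2$ least. Each statement below also holds with the indices interchanged.

\emph{Step 1: $s$ divides $w(p)$ for every shearable $p$.} By \eqref{gcdfact} and \eqref{shear}, some shear along $p$ has content $\gcd(T,k,nw(p))=\gcd(s,w(p))$. Now use the minimality of $s$.

\emph{Step 2: $s$ is prime to $A_1A_2$.} Suppose a prime $\ell$ divides both $s$ and $A_1$. If $\ell\nmid A_2$, choose $p=(x,1)$ outside $L_1$. If $\ell\mid A_2$, we may assume by symmetry that $\ell\nmid h_2$. Use Lemma \ref{crt}(i) to choose $p=(x,1)$ with $\ell\nmid w_2(p)$. Then $p$ lies in $L_2$, and so outside $L_1$. In both cases $\ell$ divides $w_1(p)$ but not $w_2(p)$. This contradicts Step 1.

\emph{Step 3: if $p=(x,y)$ is primitive with $0<sy\leq n$, and $\ell\nmid y$ is prime, then the $\ell$--part of $h_1$ divides $nh_1(p)-sy$.} We may assume that $\ell\mid h_1$. Then $L_1$ is horizontal, so $\ell\nmid h_1(p)$ and $\ell\mid w_1(p)$, whatever $x$ is. Also $\ell\nmid h_2$. By Lemma \ref{crt}(i) we may change $x$ so that $\ell\nmid w_2(p)$, while preserving its class modulo the prime-to-$\ell$ part of $A_1y$. This does not change $h_1(p)$.

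Shear along $p$, with $m$ equal to the prime-to-$\ell$ part of $A_1A_2k$. At primes other than $\ell$, this changes neither cyclicity nor the numbers in \eqref{invariants}. At $\ell$, Step 2 shows that $\ell\nmid k$. Since $\ell$ divides none of $k$, $w_2(p)$ and $h_1(p)$, the new splitting is still cyclic and has the same $s$ and $h_2$.

Finally, $\ell\nmid mw(p)$. If the assertion failed, \eqref{Bshear} would show that the $\ell$--part of $h_1$ has decreased. This contradicts minimality.

\emph{Step 4: $h_1$ divides $n-s$, and $h_1\leq2$.} By Step 3 and Lemma \ref{crt}(ii),
\begin{equation}\label{divides}
 h_1\mid n-sy\qquad\text{whenever } 0<sy\leq n \text{ and } \gcd(y,h_1)=1.
\end{equation}
Taking $y=1$ gives $h_1\mid n-s$. If $h_1$ is odd we may also take $y=2$. Then $h_1\mid s$, so $h_1=1$ by Step 2.

Suppose that $h_1$ is even, and consider $p=(x,2)$ with $x$ odd. Modulo $2$ this vector lies in $L_1$, so $h_2(p)$ is odd. By \eqref{height},
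\[
 h_1(p)=2\gcd(w_1,\ t_1-xh_1/2).
\]
If $w_1$ is even, then $t_1$ is odd by cyclicity. Thus Lemma \ref{crt}(iii) lets us choose $p$ with $h_2(p)=1$ and with one of the following two properties.

\begin{itemize}
\item If $w_1$ is even and $h_1\equiv2\pmod4$, we arrange $h_1(p)=4$. By Step 3 the odd part of $h_1$ divides $4n-2s$. It also divides $n-s$, and hence $2s$. So it equals $1$ by Step 2, and $h_1=2$.

\item Otherwise, we arrange $h_1(p)=2$, so that $w(p)=A_1/2+A_2$. Since $L_1$ is horizontal modulo $2$, Lemma \ref{crt}(iii) also gives $p'=(x',1)$ with $h_1(p')=h_2(p')=1$. Then $w(p')=A_1+A_2$. Step 1 gives $s\mid A_1/2$, so $s=1$ by Step 2. Now $h_1\mid n-1$, so $n\geq3$ and $n-2$ is prime to $h_1$. Taking $y=n-2$ in \eqref{divides} gives $h_1=2$.
\end{itemize}

\emph{Step 5: $s\leq2$.} Proposition \ref{standard}(ii) with $\kappa=1$ gives a vector $p$ with $y=h_1\leq2$ and $w(p)=1+A_2$. Symmetrically, some $p$ with $y\leq2$ has $w(p)=A_1+1$. One of the three non-zero classes modulo $2$ avoids the lines $L_i$, so Lemma \ref{crt}(iii) gives a third $p$ with $y\leq2$ and $w(p)=A_1+A_2$. By Step 1, $s$ divides all three values. Hence $s\mid2$.

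If $s=2$, then $n$ is odd, and Step 2 shows that the areas are odd. Step 4 then gives case (3). If $s=1$, then Step 4 and the coprimality of $h_1$ and $h_2$ give case (1) or (2).
\end{proof}

\subsection{The models}

Suppose that $h\in\{1,2\}$ divides $d-1$, and that $s<n$ is prime to $n$. Let $E(s,h)$ be the splitting
\[
 \Lambda_1=\Z^2,\qquad \Lambda_2=\big\langle\big(\tfrac{d-1}{h},0\big),\ (1,h)\big\rangle,\qquad V=(s,0).
\]
Every cyclic splitting with $A_1=1$ and $h_2\leq2$ is equivalent to $E(s,h_2)$. Indeed, in slit coordinates $t_2$ can be changed by multiples of $w_2$ and of $h_2$, and it is prime to $\gcd(w_2,h_2)$.

\begin{lemma}\label{thin}
If $s$ is prime to $d-1$, then $E(s,1)$ is equivalent to $E(\gcd(s,2),1)$.
\end{lemma}

\begin{proof}
The vector $p=(1,1)$ lies in both lattices and is shearable. In adapted coordinates, $\Lambda_1=\Z^2$, $\Lambda_2=\Z\times(d-1)\Z$ and $V=(T,s)$, with $s\mid T$. A shear adds $2n$ to $T$, and the map $(x,y)\mapsto(x+y,y)$ adds $s$. Both preserve the lattices.

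We may therefore take $T=\gcd(s,2n)=\gcd(s,2)$. The new content is $T$. Also $V\wedge\Lambda_2$ is generated by $\gcd(s,(d-1)T)=T$, so the new $h_2$ is $1$.
\end{proof}

\begin{lemma}\label{marginone}
A standard position with margin $1$ is equivalent to $E(1,1)$, or else $n$ is odd, $d$ is even, and it is equivalent to $E(2,1)$.
\end{lemma}

\begin{proof}
Here $A_1=1$ and $k=n-1$. By Proposition \ref{standard}(iii), we can change $T$ by any multiple of
\[
 D=\gcd\big((d-1)(n-1),\ n(d-1)+1\big)=\gcd(n-1,d).
\]
By \eqref{gcdfact} we can arrange that $sh_2=\gcd((d-1)(n-1),T)$ divides $D$. This number then divides $\gcd(n-1,T)=s$. So $h_2=1$ and $s\mid d$, and Lemma \ref{thin} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $n\geq2$]
Put $E_+=E(1,1)$. For odd $n$, put $E_-=E(2,1)$ if $d$ is even, and $E_-=E(1,2)$ if $d$ is odd. By \eqref{spin}, the pair $(\epsilon(E_+),\epsilon(E_-))$ is $(2,0)$ for even $d$ and $(1,3)$ for odd $d$. It remains to show that every splitting is equivalent to one of these models.

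If $d=2$, then $\Lambda_1=\Lambda_2=\Z^2$, and Lemma \ref{thin} suffices. Suppose $d\geq3$. By Propositions \ref{short} and \ref{reduce} we may assume that one of the cases (1)--(3) holds, with the indices chosen so that $h_1=1$. We apply Proposition \ref{standard}(ii), which requires $\kappa$ to be prime to $A_1h_2$.

In case (1), and in case (2) with $A_1$ even, take $\kappa=nA_1-1$. In case (3), take $\kappa=(nA_1-1)/2$. Each choice gives margin $1$, and Lemma \ref{marginone} finishes the proof.

In case (2) with $A_1$ odd, let $\alpha$ be the power of two in $[n/2,n)$. It is even because $n\geq3$, so $\kappa=nA_1-\alpha$ is prime to $2A_1$. We obtain a standard position with margin $\alpha$. Its first area is $1$, and its content is at most $k=n-\alpha\leq n/2$. A second application of Proposition \ref{reduce} gives $E_+$ in case (1), and $E_-$ in cases (2) and (3).
\end{proof}

\section{Surfaces of torsion one}\label{sec:one}

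Now let $n=1$, so that $V=v$. It is convenient to classify $\GL(2,\Z)$--orbits first. We return to $\SL(2,\Z)$ at the end.

\subsection{Triples}

For integers $0<a_i<A_i$, consider the cyclic splitting
\begin{equation}\label{corner}
 \Lambda_1=\Z\times A_1\Z,\qquad \Lambda_2=A_2\Z\times\Z,\qquad v=(a_2,a_1).
\end{equation}
The vectors $u_1=(-1,0)$ and $u_2=(0,1)$ are admissible. The annulus in the proof of Lemma \ref{exchange} is bounded by two staircases. Cut it along the lines $x+y=0$ and $x+y=a_1+a_2-1$. This divides it into a lattice triangle $\Delta$ of area $1/2$, a cylinder with core $u_1+u_2$, and a copy of $-\Delta$.

Thus the surface consists of $\Delta$ and $-\Delta$, with corresponding sides joined by three cylinders. Their areas are
\[
 \alpha_1=A_1-a_1,\qquad \alpha_2=A_2-a_2,\qquad \alpha_3=a_1+a_2-1.
\]
These are positive integers with sum $d-1$. Each cylinder has a primitive core and integral crossing vectors, so it is determined by its area.

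The affine symmetries of $\Delta$ permute its sides arbitrarily. Hence the $\GL(2,\Z)$--orbit depends only on the unordered triple, and we denote it by $[\alpha_1,\alpha_2,\alpha_3]$. Conversely, given an ordered triple, \emph{any} positive $a_1,a_2$ with $a_1+a_2=\alpha_3+1$ define a splitting \eqref{corner} in this orbit.

A standard position has $k=1$, and we can reduce $T$ modulo $A_2$. Since $v$ lies in neither lattice, we then have $A_1>1$ and $0<T<A_2$. So it has the form \eqref{corner}, and its margin is $\alpha_1$. In particular, every orbit is represented by a triple, and $d\geq4$.

For the splitting \eqref{corner} we have
\[
 s=\gcd(a_1,a_2),\qquad h_i=\gcd(a_i/s,\ A_i).
\]
Put $\kappa_i=a_i/(sh_i)$ and $\Gamma=\gcd(w_1h_2,\ w_2h_1)$.

\begin{lemma}\label{cusp}
The product $\kappa_1\kappa_2$ is a unit modulo $\Gamma$. The $\GL(2,\Z)$--orbit of \eqref{corner} is determined by $A_1,A_2,s,h_1,h_2$ and the class of $\pm\kappa_1\kappa_2$ modulo $\Gamma$.
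\end{lemma}

\begin{proof}
In slit coordinates put $\delta=t_1h_2-t_2h_1$. Changing $t_i$ by multiples of $w_i$ changes $\delta$ by an arbitrary multiple of $\Gamma$. Two pairs $(t_1,t_2)$ with the same $\delta$ differ by a multiple of $(h_1,h_2)$, so they are related by a power of $(x,y)\mapsto(x+y,y)$. The reflection $(x,y)\mapsto(x,-y)$ negates $\delta$. Thus the orbit is determined by $A_i,s,h_i$ and $\pm\delta$ modulo $\Gamma$.

In these coordinates $u_i=\kappa_i(t_i,h_i)+j_i(w_i,0)$ for some integers $j_i$. Therefore $\pm1=u_1\wedge u_2\equiv\kappa_1\kappa_2\delta\pmod\Gamma$.
\end{proof}

\begin{lemma}\label{transfer}
If $1\leq q\leq\alpha_3$ and $q$ is prime to $\alpha_1\alpha_2(\alpha_3+1)$, then
\[
 [\alpha_1,\alpha_2,\alpha_3]=[\alpha_1+q-1,\ \alpha_2,\ \alpha_3-q+1].
\]
\end{lemma}

\begin{proof}
Take $a_2=q$ and $a_1=\alpha_3+1-q$. Then $s=h_2=1$, so $\Gamma\mid w_1$. Keeping the areas fixed, replace $a_1$ by $A_1-a_1=\alpha_1$. This preserves $s$, $h_1$ and $h_2$, and it replaces $\kappa_1$ by $w_1-\kappa_1$. By Lemma \ref{cusp} the orbit is unchanged. The new triple is $(\alpha_3+1-q,\ \alpha_2,\ \alpha_1+q-1)$.
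\end{proof}

\subsection{Reducing the entries}

\begin{proposition}\label{least}
Let $\alpha$ be the least entry in any triple representing a given orbit. Then $\alpha\leq2$, and $\alpha$ divides all entries of every such triple that contains it.
\end{proposition}

\begin{proof}
Take a triple with $\alpha_1=\alpha$. Any margin produced by Proposition \ref{standard}(ii) is an entry of some triple for the orbit, so it is at least $\alpha$.

First take $a_2=1$ and $a_1=\alpha_3$. Then $s=h_2=1$, $h_1=\gcd(\alpha,\alpha_3)$ and $w_1\geq2$. The choice $\kappa=w_1-1$ gives margin $h_1$. Hence $\alpha\mid\alpha_3$, and by symmetry $\alpha\mid\alpha_2$.

Suppose that $\alpha\geq2$, and take $a_2=2$ and $a_1=\alpha_3-1$. Then $a_1$ is prime to $\alpha$, so $h_1=1$ and $w_1=A_1\geq3$.

If $\alpha_3$ is odd, then $s=2$, $h_2=1$, and $A_1$ is odd. The choice $\kappa=(A_1-1)/2$ gives margin $1$, a contradiction. If $\alpha_3$ is even, then $s=1$ and $h_2\leq2$. Let $\kappa$ be whichever of $A_1-1$ and $A_1-2$ is odd. It is prime to $2A_1$ and gives margin at most $2$.
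\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $n=1$]
Fix a $\GL(2,\Z)$--orbit, and let $\alpha$ be as in Proposition \ref{least}. Write the orbit as $[\alpha,\beta,\gamma]$, with $\gamma\leq\beta$ and $\gamma$ as small as possible. Put $B=\beta+1$. We claim that no integer $r$ satisfies
\begin{equation}\label{nor}
 1\leq r<\gamma,\qquad \gcd(r,B)=1,\qquad \gcd(B-r,\gamma)=1.
\end{equation}
Indeed, $q=B-r$ would be prime to $\gamma\alpha B$, because $\alpha\mid\gamma$. Lemma \ref{transfer}, applied to $(\gamma,\alpha,\beta)$, would then give a triple $(\gamma+q-1,\alpha,r)$. This contradicts the choice of $\gamma$.

The product of the primes that divide $\gamma$ but not $B$ satisfies both gcd conditions in \eqref{nor}. It must therefore equal $\gamma$. So $\gamma$ is squarefree and prime to $B$.

Suppose that $\gamma$ has prime factors $\ell'<\ell$. The numbers $\gamma/\ell$ and $\ell'\gamma/\ell$ are less than $\gamma$ and prime to $B$. They are divisible by every prime factor of $\gamma$ except $\ell$, and they are incongruent modulo $\ell$. So one of them satisfies \eqref{nor}. We conclude that $\gamma$ is $1$ or a prime.

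Suppose that $\gamma$ is an odd prime, so that $\alpha=1$. Since $r=1$ fails \eqref{nor}, we have $B\equiv1\pmod\gamma$. Since every prime $r<\gamma$ also fails, all these primes divide $B$. Thus $\beta$ is odd and prime to $\gamma-1$.

For the ordered triple $(1,\beta,\gamma)$, take $a_1=2$ and $a_2=\gamma-1$. Then
\[
 A_1=3,\qquad A_2=\beta+\gamma-1=d-3,\qquad s=2,\qquad h_1=h_2=1.
\]
Here $A_2$ is odd. Replacing $a_2$ by $A_2-1$ preserves all these numbers. Since $\Gamma\mid3$, every unit modulo $\Gamma$ is $\pm1$. So Lemma \ref{cusp} shows that the orbit is $[1,1,d-3]$, contrary to the choice of $\gamma$.

Hence $\gamma\leq2$. If $\gamma=2$, then $B$ is odd and so $\beta$ is even. The orbit is therefore one of
\[
 [1,1,d-3],\qquad [1,2,d-4]\ \ (d\geq6\text{ even}),\qquad [2,2,d-5]\ \ (d\geq7\text{ odd}).
\]
Thus there is one $\GL(2,\Z)$--orbit for $d=4$ or $5$, and there are at most two for $d\geq6$.

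For $d\geq6$, apply \eqref{spin} with $a_1=1$. The spins of $[1,1,d-3]$ and $[2,2,d-5]$ are $0$ and $2$ when $d$ is even, and $1$ and $3$ when $d$ is odd. So these are the two orbits.

Finally, a surface whose triple has two equal entries is fixed by a matrix of determinant $-1$. Each of these $\GL(2,\Z)$--orbits is therefore a single $\SL(2,\Z)$--orbit.
\end{proof}

\section{Virtual triangles and illumination}

\begin{proof}[Proof of Theorem \ref{count}]
All holonomy vectors lie in the lattice $\Z^2+\Z v$, which has covolume $1/n$. Hence $\gap(X)\geq1/(dn)$. By Theorem \ref{main}, it suffices to check equality on the representatives.

For $n=1$, use two sides of $\Delta$. For $E(1,h)$, use the slit and the saddle connection $(0,1)$ in the first torus. For $E(2,1)$, the admissible vector $(1,(n-1)/2)$ gives a cylinder $C_1$ of area $1/n$. Use its boundary and a saddle connection crossing it.

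A surface with positive gap is a Veech surface \cite{SW}. In $\HH(1,1)$ it is thus square-tiled or equivalent to the decagon \cite{GJ,McM06}. By Theorem \ref{main}, the number of classes with gap at least $1/R$ is
\[
 \#\{(d,n)\ \colon\ d\geq2,\ dn\leq R\}+\#\{(d,n)\ \colon\ d\geq2,\ dn\leq R,\ n\text{ odd}\}+O(1).
\]
The first two terms are $R\log R+O(R)$ and $\frac12R\log R+O(R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{illum}]
Call a surface \emph{good} if it has two saddle connections from one zero to the other which have equal holonomy and whose union does not separate. Cutting along them and regluing gives a connected surface with no cone points, that is, a torus. So it suffices to show that $X$ is good. Among surfaces with absolute periods $\Z^2$, being good is an open and $\SL(2,\Z)$--invariant condition.

If $v$ is rational, then $n\geq2$, and we may assume that $X$ is a model $E(s,h)$. By Lemma \ref{crt}(ii), some $p=(x,1)$ has $h_2(p)=1$. In this direction the cylinders $C_1$ and $C_2$ both have height $1-s/n>0$, and $C_1$ has width $1$. Every vector of that height in $\Z^2-v$ is therefore the holonomy of a saddle connection crossing $C_1$. In particular, one of them has the same holonomy as a saddle connection crossing $C_2$. These two do not separate, so $X$ is good.

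Now suppose that $v\notin\Q^2$. Lemmas \ref{exchange} and \ref{minkowski} still apply. There are admissible vectors $u$ in infinitely many directions, and $v\wedge u$ is rational for at most one direction. So $X$ has a splitting with a shearable vector $p$ for which $\eta=v\wedge p$ is irrational.

In adapted coordinates write $v=(t,\eta)$, and put $N=w_1(p)w_2(p)$. The shear with $m=N$ adds $Nw(p)$ to $t$, and the map $(x,y)\mapsto(x+Ny,y)$ adds $N\eta$. Both preserve the lattices. Hence the closure of the orbit of $X$ contains the surfaces given by all real values of $t$.

Choose $t$ so that $1,t,\eta$ are linearly independent over $\Q$. The resulting surface has a splitting $(\Lambda_1',\Lambda_2',v')$ with a shearable vector $p'$ not parallel to $p$. The admissibility inequalities are strict, by independence, so they persist when $t$ varies slightly.

Repeating the argument along $p'$ shows that the orbit closure contains $(\Lambda_1',\Lambda_2',v'')$ for all $v''$ near $v'$. Some of these surfaces have finite torsion at least two, and so are good. Since being good is open and invariant, $X$ is good.
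\end{proof}

\end{document}
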